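\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{theorem}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbf{R}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ls}{\lesssim}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\begin{document}
\title{Scattering for the Chern--Simons--Schr\"odinger system below the threshold charge}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract:} Every finite energy solution of the Chern--Simons--Schr\"odinger system with charge below the sharp threshold is shown to scatter, with no assumption of symmetry, smallness or spatial decay. This covers all $H^1$ data in the defocusing case, and all $H^1$ data of charge less than $8\pi$ in the self-dual case.

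\section{Introduction}

The Chern--Simons--Schr\"odinger system of Jackiw and Pi \cite{JP} is
\begin{equation}\label{css}
\begin{aligned}
&iD_t\phi + D_jD_j\phi + g|\phi|^2\phi = 0 \quad\text{on } \R\times\R^2, \qquad \phi(0)=\phi_0,\\
&\partial_t A-\nabla A_0 = J^\perp,\qquad \curl A=-\tfrac12\rho .
\end{aligned}
\end{equation}
Here $g\in\R$, $D_t=\partial_t+iA_0$, $D=\nabla+iA$, $\rho=|\phi|^2$, $J=\im(\bar\phi D\phi)$ and $J^\perp=(-J_2,J_1)$. We work in the Coulomb gauge,
\begin{equation}\label{coulomb}
A=A[\rho]:=-\tfrac12\nabla^\perp\Delta^{-1}\rho,\qquad A_0=\Delta^{-1}\curl J .
\end{equation}
The charge $\|\phi\|_{L^2}^2$ and the energy
\begin{equation}
E(\phi)=\int \big|(\nabla+iA[|\phi|^2])\phi\big|^2-\frac g2|\phi|^4\,dx
\end{equation}
are conserved. The scaling $\phi\mapsto\lambda\phi(\lambda^2t,\lambda x)$ preserves the charge, so the problem is $L^2$ critical. Define the threshold
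\begin{equation}\label{threshold}
M_*(g)=\inf\{\|v\|_{L^2}^2 : v\in H^1\setminus\{0\},\ E(v)\le0\}.
\end{equation}
The Bogomol'nyi identity $E(\phi)=\int|(D_1+iD_2)\phi|^2+\frac{1-g}2|\phi|^4$ gives $M_*(g)=\infty$ for $g<1$. In the self-dual case, $M_*(1)=8\pi$ by \cite[Theorem 2]{ALN}.

The local theory was developed in \cite{BBS}, \cite{LST} and \cite{Lim}. We use the following result of \cite{Lim}.

\begin{theorem}[Local well-posedness]\label{lwp}
The system \eqref{css}, \eqref{coulomb} is locally well-posed in $H^s$ for $s\ge1$, and charge and energy are conserved. An $H^s$ solution continues in $H^s$ as long as its $H^1$ norm stays bounded.
\end{theorem}

Below the threshold the energy is coercive (lemma \ref{coercive}), so solutions are global; see also \cite{At}. Their asymptotic behavior was determined by Liu and Smith \cite{LS} under a symmetry assumption.

\begin{theorem}[Equivariant scattering]\label{equiv}
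Let $\phi_0=e^{im\theta}v(|x|)\in L^2$. Suppose that $g<1$, or that $g\ge1$, $m\ge0$ and the charge is less than the least charge of a nonzero $m$-equivariant standing wave. Then the solution is global and scatters.
\end{theorem}

Equivariance removes the derivative from the nonlinearity, and much more is now known in that class, see for example \cite{KKO}. Without symmetry, the scattering result in the literature is that of Oh and Pusateri \cite{OP}, for data which are small in a weighted Sobolev space. We prove the threshold theorem for arbitrary data of finite energy.

\begin{theorem}[Scattering]\label{main}
Let $g\in\R$, $\phi_0\in H^1(\R^2)$ and $\|\phi_0\|_{L^2}^2<M_*(g)$. Then there are $\phi_\pm\in H^1$ such that
\begin{equation}\label{scatter}
\lim_{t\to\pm\infty}\|\phi(t)-e^{it\Delta}\phi_\pm\|_{H^1}=0 .
\end{equation}
\end{theorem}

The threshold is sharp. Indeed \eqref{scatter} forces $E(\phi_0)=\|\nabla\phi_+\|_{L^2}^2$, which is positive unless $\phi_0=0$. The main step in the proof is a bound whose constants depend only on the charge.

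\begin{theorem}[Uniform bounds]\label{uniform}
Let $\phi_0\in H^1$ and $\|\phi_0\|_{L^2}^2\le M<M_*(g)$. Then for every $N>0$,
\begin{equation}\label{nocascade}
\sup_{t\in\R}\|\min(|\nabla|,N)\phi(t)\|_{L^2}\le C(M,g)\|\min(|\nabla|,N)\phi_0\|_{L^2},
\end{equation}
and
\begin{equation}\label{globalmor}
\big\||\nabla|^{1/2}|\phi|^2\big\|_{L^2(\R\times\R^2)}^2\le C(M,g)\|\nabla\phi_0\|_{L^2}.
\end{equation}
\end{theorem}

Squaring \eqref{nocascade} and integrating against $N^{2s-3}dN$ gives $\|\phi(t)\|_{\dot H^s}\ls\|\phi_0\|_{\dot H^s}$ for $0<s<1$. We do not address well-posedness for data which are merely in $L^2$.

The method comes from Dodson's paper \cite{D1} on Schr\"odinger maps. There the bilinear virial identity of \cite{PV} is applied directly to the Littlewood--Paley pieces of a gauged equation. The magnetic term is integrated by parts using $\dv A=0$, and the estimates are closed with frequency envelopes in place of function spaces. Related bilinear arguments appear in \cite{IT} and \cite{SZ}. For the defocusing cubic equation, Wang \cite{W} combined the identity of \cite{PV} with a truncated energy and the pseudoconformal transformation to reprove the scattering theorem of \cite{D2}. Our argument has the same outline.

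Three further difficulties arise for \eqref{css}. First, the bound supplied by the interaction Morawetz estimate leaves a logarithmic divergence in the magnetic term. We remove it with a null structure and an absorption argument over small frequency balls (sections 2 and 4). Second, for $g>0$ the interaction Morawetz identity has no sign. We show that coercivity is recovered after averaging in time (section 3). Third, the potential $A_0$ has long range, and a divergent phase must be excluded (section 6).

\section{Bilinear virial estimates}

Fix $g$ and $M<M_*(g)$; implicit constants may depend on both. In sections 2--5, $\phi\in C(I;H^1)$ is a solution of charge at most $M$ on $I=[0,t_1]$. Space-time norms are taken over $I\times\R^2$, and $\|\cdot\|_p$ is the norm of $L^p(\R^2)$.

The letters $N,Q,q,r,\lambda,\mu,\nu$ denote powers of two. Let $0\le\varphi\le1$ be smooth, radial, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Put $P_{\le N}=\varphi(-i\nabla/N)$, $P_N=P_{\le N}-P_{\le N/2}$, $v_N=P_Nv$, and
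\[
\phi_{\xi,r}=\varphi\Big(\frac{-i\nabla-\xi}{r}\Big)\phi,\qquad v^z(x)=v(x+z),\qquad \omega_q(z)=q^2\la qz\ra^{-10}.
\]
An \emph{average of translates} of $v$ is its convolution with a measure of total variation $O(1)$. Smooth frequency projections are examples. The bilinear seminorms below are invariant under translation of either argument, so they grow by at most a constant factor under such averaging. We use this without comment.

Let $j=\im(\bar\phi\nabla\phi)$. Since $\dv A=0$ and $\curl A=-\rho/2$,
\begin{equation}\label{euler}
\rho A^\perp=\nabla|A|^2-2\dv(A\otimes A).
\end{equation}
The equation therefore reads $(i\partial_t+\Delta)\phi=\cV\phi$, where
\begin{equation}\label{V}
\cV=-2iA\cdot\nabla+V,\qquad V=\Delta^{-1}\curl j+2\Delta^{-1}\partial_k\partial_l(A_kA_l)-g\rho .
\end{equation}
We write $\cV_q$, $\cV_{\le\mu}$, $\cV^h$ when the coefficients $A,V$ are projected or translated. Note that $\|A_{\le\mu}\|_\infty+\|\nabla A_{\le\mu}\|_2\ls\mu$. Let $\kappa(z)=z/(2\pi|z|^2)$. From $j=i\phi\nabla\bar\phi-\frac i2\nabla\rho$ we obtain the null form
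\begin{equation}\label{null}
(-2iA\cdot\nabla+\Delta^{-1}\curl j)\,v=-i\int\kappa(z)\wedge\nabla(v\overline{\phi^z})\,\phi^z\,dz .
\end{equation}
Projecting the coefficients to frequency $q$ replaces $\kappa$ by $\kappa_q$, and $|\kappa_q|\ls q^{-1}\omega_q$.

The error terms in a virial identity are tested against functions in the algebra $\cT$ with norm $\|\chi\|_\infty+\|\nabla\chi\|_{L^{2,\infty}}$. Set
\[
\|F\|_{\cT'}=\sup_{\|\chi\|_\cT\le1}\Big|\int\chi F\,dx\Big|,\qquad \|F\|_*=\int_I\|F(t)\|_{\cT'}\,dt .
\]
Multiplication by $\chi\in\cT$ is bounded on $L^3$ and, since $\dot W^{1,3/2}\subset L^{6,3/2}$, on $\dot W^{1,3/2}$. By interpolation it is bounded on $\dot H^{1/2}$. Hence
\begin{equation}\label{dual}
\|FG\|_{\cT'}\ls\min\big(\|F\|_2\|G\|_2,\ \|F\|_{\dot H^{-1/2}}\|G\|_{\dot H^{1/2}}\big).
\end{equation}

We use two symmetric bilinear quantities,
\begin{equation}
\begin{aligned}
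\cL_\lambda(v,w)&=\sup_{\ell>0,\,z_0}\ \frac\lambda\ell\int_{|z-z_0|\le\ell}\|P_\lambda(v\overline{w^z})\|_{L^2_{t,x}}^2dz,\\
Y(v,w)&=\sup_z\|v\overline{w^z}\|_{L^2_t\dot H^{1/2}_x}.
\end{aligned}
\end{equation}
The second argument is omitted when it is $\phi$. Summing over dyadic balls,
\begin{equation}\label{avg}
\int\omega_q(z-z_0)\|P_\lambda(v\overline{w^z})\|_{L^2_{t,x}}^2dz\ls\frac q\lambda\cL_\lambda(v,w).
\end{equation}
At a fixed time, $\|P_\lambda(\phi\overline{\phi^z})\|_2^2$ has supremum $O(\min(\lambda^2,\lambda^{-1}))$ and integral $O(\min(1,\lambda^{-2}))$ in $z$, with constants depending on $\|\phi\|_{H^1}$. This gives the qualitative bound
\begin{equation}\label{finite}
\cL_\lambda(\phi,\phi)\le C(\|\phi\|_{L^\infty_tH^1})\,|I|\min(\lambda^2,\lambda^{-1/2}).
\end{equation}

\begin{lemma}\label{basic}
(a) If $v$ or $w$ has Fourier support in a ball of radius $O(r)$, then $\sup_z\|P_\lambda(v\overline{w^z})\|^2_{L^2_{t,x}}\ls\frac r\lambda\cL_\lambda(v,w)$.

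(b) $\sup_z\|P_\lambda(v\overline{v^z})\|^2_{L^2_{t,x}}\ls\sum_{\lambda'\ge\lambda}\frac{\lambda}{\lambda'}\cL_{\lambda'}(v,v)$.

(c) $\cL_\lambda(v,w)\ls\cL_\lambda(v,w_{\le\nu})+\sum_{N>\nu}\cL_\lambda(v,w_N)$ for every $\nu$.
\end{lemma}

\emph{Proof:} For (a), write the localized factor as its convolution with a kernel bounded by $C\omega_r$, and use \eqref{avg}.

For (b), let $k$ be the kernel of $P_\lambda^2$. Then
\[
\Phi(z):=\|P_\lambda(v\overline{v^z})\|_{L^2_{t,x}}^2=\int k(h)\,\big\la v\overline{v^h},(v\overline{v^h})^z\big\ra_{L^2_{t,x}}\,dh .
\]
Apply \eqref{avg} in $z$ to $P_{\le\lambda}\Phi$. By the second expression, $|P_{>\lambda}\Phi|$ is at most $C\int|k(h)|\sum_{\lambda'\ge\lambda}\|P_{\lambda'}(v\overline{v^h})\|^2_{L^2_{t,x}}dh$, and \eqref{avg} applies in $h$.

For (c), fix $\ell$ and $z_0$. By (a), a piece with $N\le1/\ell$ contributes at most $C(\ell N\cL_\lambda(v,w_N))^{1/2}$ to the norm, and these are summed by Cauchy--Schwarz. The pieces with $N>1/\ell$ have frequency $\sim N$ in $z$. They are almost orthogonal for the measure $|\psi((z-z_0)/\ell)|^2dz$, where $\hat\psi\in C_0^\infty$ and $|\psi|\ge1$ on the unit ball. $\Box$

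Next we estimate the nonlinearity. Define
\begin{align}
\mathcal C_q(v,w)&=\sup_{z,z'}\|\overline{w^{z'}}\,\cV_qv^z\|_*,\\
Z_q(w)^2&=\sup_z\|\min(1,|\nabla|/q)^{1/2}(w\overline{\phi^z})\|_{L^2_{t,x}}^2\notag\\
&\qquad+\frac1q\sup_{z_0}\int\omega_q(z-z_0)\|w\overline{\phi^z}\|^2_{L^2_t\dot H^{1/2}}dz,\\
H_q(\xi)^2&=\sum_{\lambda\ge q}\frac\lambda q\sup_z\|P_\lambda(\phi_{\xi,2^{10}q}\overline{\phi^z})\|^2_{L^2_{t,x}} .
\end{align}
Clearly $Z_q(w)^2\ls q^{-1}Y(w)^2$. If $\lambda\le r$, then $\phi$ may be replaced by $\phi_{\xi,4r}$ in the second factor of $P_\lambda(\phi_{\xi,r}\overline{\phi^z})$. Using lemma \ref{basic}(b) for these $\lambda$, lemma \ref{basic}(a) for the others, and \eqref{avg}, we get for $q\le r$
\begin{equation}\label{Z}
\begin{aligned}
Z_q(\phi_{\xi,r})^2&\ls\sum_\lambda\min(1,\lambda/q)\,\cL_\lambda(\phi_{\xi,4r}),\\
Y(\phi_{\xi,r})^2&\ls\sum_\lambda\min(r,\lambda)\,\cL_\lambda(\phi_{\xi,4r}).
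\end{aligned}
\end{equation}

\begin{lemma}\label{coupling}
Fix $\xi$, $w$ and $r$, where $r=0$ is allowed. Let $\Gamma_q=Z_q(\phi_{\xi,2^{10}r})Z_q(w)$ for $q\le r$, and $\Gamma_q=q^{-1/2}H_q(\xi)Y(w)$ for $q>r$. Then
\begin{gather}
\sup_{z,z'}\|\rho_q\,\phi^z_{\xi,64\max(q,r)}\,\overline{w^{z'}}\|_*\ls\Gamma_q,\label{cubic}\\
\mathcal C_q(\phi_{\xi,4\max(q,r)},w)\ls\sum_{q'\ge q/8}\Gamma_{q'} .\label{full}
\end{gather}
\end{lemma}

\emph{Proof:} Let $Q=64\max(q,r)$ and $v=\phi_{\xi,Q}$; we suppress the translations of $v$ and $w$. The scalar term $\rho_qv\bar w$ and the magnetic term from \eqref{null} are the case $\phi'=\phi''=\phi$ of
\begin{equation}\label{forms}
\int k_q(z)\,(v\overline{\phi'^z})\,\overline{(w\overline{\phi''^z})}\,dz,\qquad
\int\kappa_q(z)\wedge\nabla(v\overline{\phi'^z})\,\overline{(w\overline{\phi''^z})}\,dz,
\end{equation}
where $k_q$ is the kernel of $P_q$. Only frequencies of $\phi'$ and $\phi''$ within $2q$ of each other contribute. So each expression is the sum of a near term, with $\phi'=\phi''=n:=\phi_{\xi,16Q}$, and far terms, in which $\phi'$ and $\phi''$ are averages of translates of $\phi-\phi_{\xi,4Q}$. In a far term $v\overline{\phi'^z}$ has frequency at least $2Q$. By \eqref{dual}, the far terms of both types are bounded by
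\begin{equation}\label{cross}
\frac Cq\int\omega_q(z)\|v\overline{\phi'^z}\|_{L^2_t\dot H^{1/2}}\|w\overline{\phi''^z}\|_{L^2_t\dot H^{1/2}}\,dz\ls\Gamma_q .
\end{equation}

If $q\le r$, then \eqref{cross} also applies to the near magnetic term. Splitting $v\bar w$ at frequency $q$ and using \eqref{dual}, the near scalar term is at most
\[
C\|P_q|n|^2\|_{L^2_{t,x}}\|\min(1,|\nabla|/q)^{1/2}(v\bar w)\|_{L^2_{t,x}}\ls Z_q(n)Z_q(w).
\]
If $q>r$, subtract $i\xi$ from the derivatives of both $v$ and $n$, which does not change $\nabla(v\overline{n^z})$. Both near terms are then averages of expressions $P_q(n'\overline{n''})\,v'\bar w$, with $n',n'',v'$ translates of $n,n,v$. The first factor is $O(q^{-1/2}H_q(\xi))$ in $L^2_t\dot H^{-1/2}$, and \eqref{dual} gives $\Gamma_q$. This proves \eqref{cubic} and the same bound for the magnetic term.

For the quintic term write $A\otimes A=\sum_{q'}\Xi_{q'}$, where
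\begin{equation}\label{Xi}
\Xi_{q'}=A_{q'}\otimes A_{\le q'}+A_{\le q'/2}\otimes A_{q'} .
\end{equation}
Only $q'\ge q/8$ contributes at frequency $q$. Now $q'A_{q'}$ is an average of translates of $\rho_{q'}$, and $\|A_{\le q'}/q'\|_\cT\ls1$. Also $P_q\Delta^{-1}\partial_k\partial_l$ has a uniformly integrable kernel. Thus \eqref{cubic} at frequency $q'$ bounds the contribution of $\Xi_{q'}$. $\Box$

The total forcing of the ball $B(\xi,r)$ is measured by
\begin{equation}
\sigma(\xi,r)=\sum_q\min(1,q/r)^{1/2}\,\mathcal C_q(\phi_{\xi,4\max(q,r)},\phi_{\xi,r}).
\end{equation}
Summing \eqref{full} gives
\begin{equation}\label{source}
\sigma(\xi,r)\ls\sum_{q\le r}\Big(\frac qr\Big)^{1/2}Z_q(\phi_{\xi,2^{10}r})^2+\frac{Y(\phi_{\xi,r})^2}r+\sum_{q>r}\Big(\frac rq\Big)^{1/4}H_q(\xi)^2 .
\end{equation}

Fix a dyadic $c_1$ so that $\|A_{\le\mu}\|_\infty\le\lambda/100$ whenever $\mu\le c_1\lambda$. Write $m(v)=\|v\|_{L^\infty_tL^2_x}^2$.

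\begin{theorem}[Bilinear virial estimate]\label{virial}
Let $v,w$ have bounded Fourier support and solve
\[
(i\partial_t+\Delta-\cV_{\le\mu})v=f,\qquad(i\partial_t+\Delta-\cV_{\le\mu'})w=f',\qquad\mu,\mu'\le c_1\lambda,
\]
where $\mu'=0$ (no potential) is allowed. Then
\begin{equation}\label{bil}
\cL_\lambda(v,w)\ls m(v)m(w)+S(v)m(w)+m(v)S(w),
\end{equation}
with $S(v)=\sup_z\|\overline{v^z}f\|_*+\sum_{q\le\mu}\frac q\lambda\mathcal C_q(v,v)$, and likewise for $w$. If both Fourier supports lie in balls of radius $\lambda/1000$, the sums over $q$ may be omitted.
\end{theorem}

\emph{Proof:} The function $U(t,x,z)=v\overline{w^z}$ solves
\begin{equation}\label{Ueq}
\begin{aligned}
\partial_tU={}&i(\Delta_x-2\nabla_x\cdot\nabla_z)U-2A_{\le\mu}\cdot(\nabla_x-\nabla_z)U\\
&-2A^z_{\le\mu'}\cdot\nabla_zU-i(V_{\le\mu}-V^z_{\le\mu'})U-i\mathcal F,
\end{aligned}
\end{equation}
with $\mathcal F=f\overline{w^z}-v\overline{f'^z}$. Because $\dv A=0$, every solution of \eqref{Ueq} satisfies
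\begin{equation}\label{identity}
\begin{aligned}
\frac d{dt}\iint\Theta(z)|U|^2={}&-2\iint\nabla\Theta\cdot\big[\im(\bar U\nabla_xU)+(A_{\le\mu}-A^z_{\le\mu'})|U|^2\big]\\
&+2\im\iint\Theta\,\bar U\mathcal F .
\end{aligned}
\end{equation}

Suppose that $U$ has $x$-frequency in $B(\zeta_0,\lambda/20)$, where $\lambda/2\le|\zeta_0|\le2\lambda$. Take
\[
\Theta(z)=\theta\Big(\frac{\zeta_0}{|\zeta_0|}\cdot\frac{z-z_0}{\sqrt{\ell^2+|z-z_0|^2}}\Big),
\]
where $\theta'\ge0$ is supported in $[-\frac12,\frac12]$ and equals $1$ on $[-\frac14,\frac14]$. Then $\|\Theta\|_\cT\ls1$, and $|\nabla\Theta|\gtrsim1/\ell$ on $B(z_0,\ell/4)$. Moreover $\zeta\cdot\nabla\Theta\ge\frac\lambda{10}|\nabla\Theta|$ for all $\zeta\in B(\zeta_0,\lambda/20)$. By Plancherel's theorem in $x$ and the choice of $c_1$, the first term on the right of \eqref{identity} is at most $-\frac\lambda{10}\iint|\nabla\Theta||U|^2$.

In the last term of \eqref{identity}, $\bar vf$ is tested against $\int\Theta(z)|w^z|^2dz$, which has norm $O(m(w))$ in $\cT$. The term with $f'$ is symmetric. Integrating in time proves the last assertion of the theorem.

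In general, cover the support of $P_\lambda$ by $O(1)$ smooth bumps adapted to such balls. Applying one of them to $v\overline{w^z}$ gives $\int k(h)v^h\overline{w^{z+h}}dh$ with $|k|\ls\omega_\lambda$. This again solves an equation of the form \eqref{Ueq}, since $v^h$ solves the equation of $v$ with right side $f^h+(\cV^h_{\le\mu}-\cV_{\le\mu})v^h$. The operator $\cV_q^h-\cV_q$ is $\min(1,q|h|)$ times an average of translates of $\cV_q$. The test functions are now $\int\Theta(z)\overline{w^{z+h}}w^{z+h'}dz$, still of norm $O(m(w))$. This gives \eqref{bil}. $\Box$

We apply the theorem to $v=\phi_{\xi,r}=P\phi$ with $\mu=\min(r,c_1\lambda)$. Then
\[
f=\sum_{q\le\mu}[P,\cV_q]\phi+\sum_{q>\mu}P\cV_q\phi .
\]
In each term $\phi$ may be replaced by $\phi_{\xi,4\max(q,r)}$, and the commutator gains $q/r$ as above. Writing $S_\lambda$ to display the dependence on $\lambda$, we have $S_\lambda(v)\ls\sum_q\min(1,q/\mu)\,\mathcal C_q(\phi_{\xi,4\max(q,r)},v)$. Consequently
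\begin{equation}\label{Ssum}
S_\lambda(v)\ls\sigma(\xi,r)\ \text{ for }\lambda\gtrsim r,\qquad
\sum_{\lambda\ls r}(\lambda/r)^{1/2}S_\lambda(v)\ls\sigma(\xi,r).
\end{equation}
Since $\cV_{\le r}$ is symmetric, we also have
\begin{equation}\label{mass}
m(\phi_{\xi,r})\le\|\phi_{\xi,r}(0)\|_2^2+C\sigma(\xi,r).
\end{equation}

\section{Interaction Morawetz estimates}

Let $g_+=\max(g,0)$ and $D^v=\nabla+iA[|v|^2]$. The Hardy--Littlewood--Sobolev inequality gives $\|A[|v|^2]v\|_2\ls\|v\|_2\|v\|_4^2$.

\begin{lemma}\label{coercive}
There is $c_0>0$ such that for $v\in H^1$ with $\|v\|_2^2\le M$,
\begin{equation}\label{coer}
\|D^vv\|_2^2\ge\Big(\frac{g_+}2+c_0\Big)\|v\|_4^4,\qquad E(v)\sim\|\nabla v\|_2^2 .
\end{equation}
\end{lemma}

\emph{Proof:} The second claim follows from the first. For $g\le0$ the first follows from the diamagnetic and Gagliardo--Nirenberg inequalities.

If it fails for some $g>0$, there are $v_n$ with $\|v_n\|_4=1$ and $E(v_n)\to0$. They are bounded in $H^1$, so after translations a subsequence converges weakly to some $v\ne0$. Let $w_n=v_n-v$. By local compactness $v\bar w_n\to0$ in $L^{4/3}$, and both $w_n$ and $A[|w_n|^2]$ tend to $0$ in $L^4_{loc}$ while staying bounded in $L^4$. Hence $D^{v_n}v_n=D^vv+D^{w_n}w_n+o(1)$ in $L^2$, and $D^{w_n}w_n\rightharpoonup0$. The Brezis--Lieb lemma gives $E(v_n)=E(v)+E(w_n)+o(1)$. By \eqref{threshold}, $E(v)>0$ and $E(w_n)\ge0$ for large $n$, a contradiction. $\Box$

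In the rest of this section $u\in C^1(I;H^\infty)$, and $\cA$ is a real vector field which is $C^1$ in time and bounded together with its spatial derivatives. We write
\[
D=\nabla+i\cA,\qquad \rho=|u|^2,\qquad J=\im(\bar uDu),\qquad \cA^e=\cA-A[\rho].
\]
Define $e_0,e_1,e_2$ by
\begin{equation}\label{laws}
\begin{aligned}
\partial_t\rho+2\dv J&=e_0,\\
\partial_tJ_k+2\partial_l\re(\overline{D_lu}D_ku)-\tfrac12\partial_k\Delta\rho-\tfrac g2\partial_k\rho^2&=e_k .
\end{aligned}
\end{equation}
They vanish for a solution of \eqref{css}, because its Lorentz force $\rho J^\perp+2(\curl A)J^\perp$ is zero. Put
\begin{equation}
e(t)=\sum_{k=0}^2\|e_k\|_{\cT'}+\sup_{z_0}\iint\frac{|\cA^e(x)|^2\rho(x)\rho(y)}{|x-y-z_0|}\,dx\,dy .
\end{equation}

\begin{proposition}\label{morawetz}
There is $\delta_0>0$ with the following property. If $\|u(t)\|_2^2\le M$ and $\|Du(t)\|_2\le\delta\le\delta_0$ on $I$, and $\int_Ie\,dt\le\delta$, then
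\begin{equation}\label{morconc}
Y(u,u)^2+\sup_\lambda\lambda\cL_\lambda(u,u)\ls\delta .
\end{equation}
\end{proposition}

Let $z=x-y$, $\cG=Du(x)\bar u(y)+u(x)\overline{Du}(y)$ and $d(t)=\|\rho\|^2_{\dot H^{1/2}}$. For a weight $a(z)$ with $\|\nabla a\|_\cT\ls1$, set
\begin{align*}
\cM_a&=\iint\nabla a(z)\cdot\big(J(x)\rho(y)-\rho(x)J(y)\big),\\
\cQ_a&=2\iint a_{kl}(z)\re(\cG_k\bar\cG_l)-\frac g2\iint\Delta a(z)\,\rho(x)\rho(y)\big(\rho(x)+\rho(y)\big).
\end{align*}
The computation of \cite{PV} and \cite{CGT}, which uses only \eqref{laws}, gives
\begin{equation}\label{morid}
\dot\cM_a=\cQ_a+O(e),\qquad|\cM_a|\ls\delta .
\end{equation}
With $\cG'=Du(x)u(y)-u(x)Du(y)$ one has
\[
a_{kl}\re(\cG_k\bar\cG_l)=a_{kl}\re(\cG'_k\bar\cG'_l)+a_{kl}\partial_k\rho(x)\partial_l\rho(y).
\]
For $a=|z|$, whose functionals we call $\cM_0$ and $\cQ_0$, it follows that
\begin{equation}\label{half}
\iint a_{kl}\re(\cG_k\bar\cG_l)\gtrsim d .
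\end{equation}
We will use Hardy's inequality $\int|x-y|^{-1}|F(x)|^2dx\ls\|F\|^2_{\dot H^{1/2}}$ repeatedly.

Given $\ell>0$, split $\rho=\rho_\le+\rho_>$ sharply at frequency $1/\ell$, and let
\[
d_\ell=\|\rho_\le\|^2_{\dot H^{1/2}},\qquad K_\ell=\iint\la z/\ell\ra^{-3}|\cG|^2 .
\]
Expanding the square shows that for any cutoff $\chi$,
\begin{equation}\label{galilei}
\iint\chi(x)^2\chi(y)^2|\cG|^2\ge2\|\chi u\|_2^2\,\inf_\xi\|\chi(D-i\xi)u\|_2^2 .
\end{equation}
If $\chi=1_B$ for a ball $B$ of radius $\ell$, the right side is at least $\frac12\|\nabla\rho\|^2_{L^1(B)}$ by the diamagnetic inequality. Applying the Poincar\'e--Sobolev inequality and averaging over the center of $B$,
\begin{equation}\label{kinetic}
K_\ell\gtrsim\ell^{-2}\int_{|h|\le\ell}\|\rho-\rho^h\|_2^2\,dh\gtrsim\|\rho_>\|_2^2 .
\end{equation}

The next lemma localizes the coercivity and averages over scales, following an idea of \cite{D3} and \cite{DM}. Here it is essential that the low frequencies cost only $d_\ell$.

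\begin{lemma}\label{weight}
For suitable $\eta\ll1\ll R$, let $a_\ell(z)=\frac1{R-1}\int_1^R\sqrt{(\ell s/\eta)^2+|z|^2}\,ds$. Then for all $\ell>0$,
\begin{equation}\label{Q}
\cQ_{a_\ell}\ge c\,\ell^{-1}K_\ell-Cd_\ell-Ce .
\end{equation}
\end{lemma}

\emph{Proof:} Only the last term of $e$ will be used, so by scaling we may take $\ell=1$. Let $\cQ^s$ correspond to the weight $(s/\eta)^2\la\eta z/s\ra$. Then $\cQ_{a_1}$ is a positive multiple of $\int_1^R\cQ^s\,ds/s$, and
\[
\cQ^s\ge2K_{s/\eta}-2g_+\iint\la\eta z/s\ra^{-1}\rho(x)^2\rho(y).
\]
Put $\mathcal E=\|\rho_>\|_2^2+\eta^{-1}Rd_1$. By Hardy's inequality,
\begin{equation}\label{localL4}
\sup_y\int\frac{\rho(x)^2\,dx}{1+|x-y|/R}\ls\mathcal E .
\end{equation}
Let $0\le\chi_p\le1$ equal $1$ on $B(p,(1-\eta)s)$ and vanish off $B(p,s)$, with $|\nabla\chi_p|\ls1/(\eta s)$. Write $d'p=dp/(\pi s^2)$, $M_p=\int\chi_p^2\rho$ and $W_p=\int\chi_p^4\rho^2$. Let $c_p$ be the value at $p$ of $A[1_{B(p,3s)^c}\rho]$.

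Apply \eqref{coer} to $e^{-i(\xi-c_p)\cdot x}\chi_pu$. For $\vartheta>0$ and every $\xi$ this gives
\[
\|\chi_p(D-i\xi)u\|_2^2\ge(1-\vartheta)\Big(\frac{g_+}2+c_0\Big)W_p-C_\vartheta X_p-C_\vartheta\|\chi_p\cA^eu\|_2^2,
\]
where $X_p=\int\rho\,(|\nabla\chi_p|^2+\chi_p^2|A[(1-\chi_p^2)\rho]-c_p|^2)$. Fix $\vartheta$ with $(1-\vartheta)^3(\frac{g_+}2+c_0)\ge\frac{g_+}2$. For small $\eta$,
\[
\la\eta z/s\ra^{-3}\ge\vartheta\la z\ra^{-3}+(1-\vartheta)^2\int\chi_p(x)^2\chi_p(y)^2d'p .
\]
We use \eqref{galilei} only for those $p$ with $M_p\ge\eta$. The result is
\begin{equation}\label{three}
\begin{aligned}
\cQ^s\ge{}&2\vartheta K_1-2g_+\Big[\iint\la\eta z/s\ra^{-1}\rho(x)^2\rho(y)-\int M_pW_p\,d'p\Big]\\
&-C\int_{M_p<\eta}M_pW_p\,d'p-C\int_{M_p\ge\eta}M_pX_p\,d'p-CRe .
\end{aligned}
\end{equation}

The bracket is the integral of $\rho(x)^2\rho(y)$ against a kernel bounded by $C\eta1_{|z|\le s}+C\eta^{-1}\min(|z|/s,s/|z|)$. By \eqref{localL4}, its integral against $ds/s$ is $O((\eta\log R+\eta^{-1})\mathcal E)$. The next term is at most $C\eta\|\rho_>\|_2^2+Csd_1\ls\eta\mathcal E$.

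For the term with $X_p$, let
\[
h_s(y)=\int\frac{s\rho(x)\,dx}{(s+|x-y|)^2},\qquad I_y(x)=\int_{B(y,4s)}\frac{\rho(x')\,dx'}{|x-x'|}.
\]
Let $x,y\in B(p,s)$. The charge in $B(p,3s)$ is $O(sh_s(y))$. So if $M_p\ge\eta$, then $\int\rho|\nabla\chi_p|^2\ls\eta^{-3}h_s(y)^2$. Also
\[
|A[(1-\chi_p^2)\rho](x)-c_p|\ls\eta^{-1}h_s(y)+1_{|x-p|\ge(1-2\eta)s}\,I_y(x).
\]
For fixed $x$, the indicator restricts $p$ to a set of $d'p$ measure $O(\eta)$. Thus
\[
\int_{M_p\ge\eta}M_pX_p\,d'p\ls\int\rho(y)\Big[\eta^{-3}h_s(y)^2+\eta\int_{B(y,2s)}\rho I_y^2\Big]dy .
\]
By Hardy--Littlewood--Sobolev and \eqref{localL4}, the inner integral is at most $C\|\rho\|^2_{L^2(B(y,4s))}\ls\mathcal E$. Furthermore $\int_1^Rh_s(y)^2ds/s\ls\mathcal E$. For $\rho_>$ this follows from Cauchy--Schwarz on dyadic annuli and Young's inequality, while $\rho_\le$ contributes at most $Cs^{1/2}\|\rho_\le\|_4\ls(sd_1)^{1/2}$ to $h_s$.

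Averaging \eqref{three}, we obtain
\[
\frac1{\log R}\int_1^R\cQ^s\frac{ds}s\ge2\vartheta K_1-C\Big(\eta+\frac{\eta^{-3}}{\log R}\Big)\mathcal E-CRe .
\]
Choose $\eta$ small and then $R$ large, and absorb $\|\rho_>\|_2^2$ by \eqref{kinetic}. $\Box$

\emph{Proof of proposition \ref{morawetz}:} We first prove $\int_Id\,dt\ls\delta$. By the diamagnetic and Sobolev inequalities, $\|\rho\|_2\ls\delta$ and $d\ls\delta^3$. So we may assume $|I|\ge\delta^{-2}$.

\emph{Step 1: a partition of time.} For a large constant $\Lambda$, let
\[
\tau(t)=\sup\Big\{s\le|I|/100:\int_{I\cap[t-s,t+s]}\|\rho\|_2^2\le\Lambda\Big\}.
\]
This function is $1$-Lipschitz, and $\tau\gtrsim\delta^{-2}$. Take a smooth $\theta\ge0$ supported in $[-1,1]$ with $\sum_k\theta(\cdot-k)^2=1$, and set $\theta_k(t)=\theta(4\int_0^t\tau^{-1}-k)$. For each $\theta_k\not\equiv0$, let $\tau_k$ be the value of $\tau$ at a point of its support. On this support $\tau\sim\tau_k$ and $|\dot\theta_k|\ls1/\tau_k$, and its length is less than $\tau_k$. In particular
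\[
\Lambda_k:=\int\theta_k^2\|\rho\|_2^2\le\Lambda .
\]
Let $b_k=\delta$ if $\theta_k$ is nonzero at an endpoint of $I$, and $b_k=0$ otherwise. Define
\[
G_k=\int\theta_k^2\dot\cM_0+C_*\Big(\tau_k^{-1/2}+\int\theta_k^2e+b_k\Big).
\]

We have $|\nabla a_\ell-z/|z||\ls\la z/\ell\ra^{-2}$ and $|J(x)\rho(y)-\rho(x)J(y)|\le|u(x)||u(y)||\cG|$. Therefore $|\cM_{a_\ell}-\cM_0|\ls K_\ell^{1/2}$. Integrate $\theta_k^2(\dot\cM_{a_\ell}-\dot\cM_0)$ by parts, and use
\[
C\int\theta_k|\dot\theta_k|K_\ell^{1/2}\le\frac c{2\ell}\int\theta_k^2K_\ell+\frac{C'\ell}{\tau_k}.
\]
With \eqref{morid} and \eqref{Q}, this gives for every $\ell\le\tau_k^{1/2}$
\begin{equation}\label{everyell}
\frac c{2\ell}\int\theta_k^2K_\ell\le\int\theta_k^2\dot\cM_0+C\Big(\tau_k^{-1/2}+\int\theta_k^2e+b_k\Big)+C\int\theta_k^2d_\ell .
\end{equation}
Take $\ell=\tau_k^{1/2}$, and note that $d_\ell\ls\ell^{-3}$ and $\|\rho_\le\|_2^2\ls\ell^{-2}$. For $C_*$ large, \eqref{everyell} and \eqref{kinetic} give
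\begin{equation}\label{Gk}
G_k\ge\tau_k^{-1/2}+\int\theta_k^2e,\qquad\Lambda_k\tau_k^{-1/2}\ls G_k,\qquad\int\theta_k^2\cQ_0\le G_k .
\end{equation}
None of these constants depends on $\Lambda$.

\emph{Step 2: the sum of the $G_k$.} Since $\sum\theta_k^2=1$,
\[
\sum_kG_k\ls\delta+\sum_k\tau_k^{-1/2}\ls\delta+\int_I\tau^{-3/2}.
\]
The set where $\tau=|I|/100$ contributes $O(\delta)$. Elsewhere $\int_{|s-t|\le\tau(t)}\|\rho(s)\|_2^2ds=\Lambda$. If $|s-t|\le\tau(t)$, then $\tau(t)\ge\max(|t-s|,\tau(s)/2)$. By Fubini's theorem and \eqref{Gk},
\[
\int_I\tau^{-3/2}\ls\delta+\frac1\Lambda\int_I\tau^{-1/2}\|\rho\|_2^2\ls\delta+\frac1\Lambda\sum_kG_k .
\]
Fixing $\Lambda$ large gives $\sum_kG_k\ls\delta$.

\emph{Step 3: decay at small scales.} For real $n>0$ let
\[
F(n)=\int\theta_k^2\,\|\min(|\nabla|,n)^{1/2}\rho\|_2^2\,dt .
\]
With $\ell=1/n$ we have $F'=\int\theta_k^2\|\rho_>\|_2^2$ and $F-nF'=\int\theta_k^2d_\ell$. For $n\ge G_k$, \eqref{kinetic} and \eqref{everyell} give $nF'\le C(G_k+F-nF')$. That is, $nF'\le(1-c_2)(G_k+F)$ for some $c_2\in(0,1)$.

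Since $F(G_k)\le\Lambda G_k$, integration yields $G_k+F(n)\le(1+\Lambda)G_k(n/G_k)^{1-c_2}$. Choose $\ell=1/(\Lambda'G_k)$ with $\Lambda'$ large. Returning to \eqref{everyell},
\begin{equation}\label{smallK}
\int\theta_k^2K_\ell\ls\Lambda\Lambda'^{-c_2}.
\end{equation}

\emph{Step 4: no concentration at this scale.} Let $\Psi(t)=\iint e^{-|z|^2/\ell^2}\rho(x)\rho(y)$. Then $\Psi\ls\min(1,\ell^2\|\rho\|_2^2)$. By \eqref{laws},
\[
|\dot\Psi|\ls\ell^{-1}\Psi^{1/2}K_\ell^{1/2}+e\ls\|\rho\|_2K_\ell^{1/2}+e .
\]
If $\ell\le1$, then $\Psi\ls\delta^2$. If $\ell\ge1$, then $G_k\le1/\Lambda'$. As $\theta_k$ vanishes somewhere on $I$, \eqref{Gk} and \eqref{smallK} then give
\[
\sup_t\theta_k^2\Psi\le\int|\partial_t(\theta_k^2\Psi)|\ls\Lambda^{1/2}\ell\tau_k^{-1/2}+\Lambda\Lambda'^{-c_2/2}+G_k\ls\Lambda\Lambda'^{-c_2/2}.
\]
So $\theta_k\Psi^{1/2}$ is as small as we wish, if $\Lambda'$ is large and $\delta_0$ is small.

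Every ball of radius $\ell$ has charge $O(\Psi^{1/2})$. Split the potential term of $\cQ_0$ at $|z|=\ell$. For $|z|\le\ell$, apply Hardy's inequality to the pieces $\chi\rho$ of a smooth partition at scale $\ell$, which satisfy $\sum\|\chi\rho\|^2_{\dot H^{1/2}}\ls d+\ell^{-1}\|\rho\|_2^2$. With \eqref{half} this gives
\[
\cQ_0\ge cd-C\Psi^{1/2}d-C\ell^{-1}\|\rho\|_2^2 .
\]
Hence $\int\theta_k^2d\le C\Lambda\Lambda'G_k+\frac14\int\theta_kd$. Since $\sum\theta_k\le2$, summing in $k$ proves $\int_Id\ls\delta$.

\emph{Step 5: translates.} Use \eqref{morid} with $a=\sqrt{\ell^2+|z-z_0|^2}$, $\ell\ge0$. The potential term is $O(d)$ by Hardy's inequality. For any $F$ with $\|F\|_1\ls1$, H\"older's inequality and Hardy--Littlewood--Sobolev give
\begin{equation}\label{AF}
\iint\frac{|A[F](x)|^2\rho(x)\rho(y)}{|x-y-z_0|}\ls\|F\|_{8/5}^2\|\rho\|_2\|\rho\|_{4/3}\ls\|F\|_{\dot H^{1/2}}\|\rho\|_{\dot H^{1/2}} .
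\end{equation}
Taking $F=\rho$, we see that replacing $D$ by $\nabla$ in $\cG$ costs $O(d+e)$. So $\cG^0=\nabla u(x)\bar u(y)+u(x)\nabla\bar u(y)$ satisfies
\[
\int_I\iint a_{kl}\re(\cG^0_k\bar\cG^0_l)\ls\delta
\]
uniformly in $\ell$ and $z_0$. The case $\ell>0$ gives $\lambda\cL_\lambda(u,u)\ls\delta$. The case $\ell=0$, with centers $0$ and $\pm z_0$, bounds the left side of \eqref{half} for the functions $u+cu^{z_0}$, $c^4=1$, with the zero connection. Polarization gives $Y(u,u)^2\ls\delta$. $\Box$

\section{Growth of the high frequencies}

Suppose that $\|\min(|\nabla|,1)\phi(0)\|_2\le\epsilon$. Let $u=\phi_{\le1}$, and fix a dyadic $\nu\sim\epsilon^{1/2}$. The role of the frequency envelope is played by
\begin{equation}
\alpha_N^2=\|1_{N/4\le|\nabla|\le4N}\phi(0)\|_2^2+\sup_{N/2\le|\xi|\le2N}\sigma(\xi,2^{-30}N),\qquad T_N=\sum_{N'\ge N}\alpha_{N'}^2 .
\end{equation}
The function $\phi_N$ is a sum of $O(1)$ averages of translates of these $\phi_{\xi,2^{-30}N}$. Thus $m(\phi_N)\ls\alpha_N^2$ by \eqref{mass}. Also define
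\begin{align*}
f_N&=(i\partial_t+\Delta-\cV_{\le N/16})\phi_{\le N},\qquad H_q=\sup_{|\xi|\le2^{40}q}H_q(\xi),\\
\beta_N^2&=N^{-1}Y(\phi_N)^2+\sum_{q\le N}(q/N)^{1/2}Z_q(\phi_N)^2,\\
R_N&=\sum_{N/8\le N'\le8N}\beta_{N'}^2+\sum_{q\ge2^{-30}N}(N/q)^{1/4}H_q^2 .
\end{align*}
Then for every $w$,
\begin{equation}\label{RN}
\begin{aligned}
\alpha_N^2&\le\|1_{N/4\le|\nabla|\le4N}\phi(0)\|_2^2+CR_N,\\
\sup_z\|\overline{w^z}f_N\|_*&\ls(R_N/N)^{1/2}\,Y(w).
\end{aligned}
\end{equation}
The first bound is \eqref{source}. For the second, write
\[
f_N=\sum_{q\le N/16}[P_{\le N},\cV_q]\phi+\sum_{q>N/16}P_{\le N}\cV_q\phi .
\]
The commutators gain $q/N$ and involve only frequencies $7N/8\le|\xi|\le17N/8$ of $\phi$. Cover these by balls of radius $r=2^{-30}N$, and use \eqref{full} and $Z_q(w)\ls q^{-1/2}Y(w)$. The other terms involve only frequencies $|\xi|\le34q$. Cover these by balls of radius $q$, and use \eqref{full} with $r=0$. Cauchy--Schwarz in $q$ gives \eqref{RN}.

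Let $S_0=\sup_z\|\overline{\phi^z_{\le\nu}}f_\nu\|_*$. We make the bootstrap assumptions
\begin{gather}
\sup_{t\in I}\|\min(|\nabla|,1)\phi(t)\|_2\le C_1\epsilon,\label{H1}\\
Y(u,u)^2+\sup_\lambda\lambda\cL_\lambda(u,u)\le C_1\epsilon,\label{H2}\\
T_\nu+S_0\le1,\qquad T_1\le\epsilon .\label{H3}
\end{gather}
Implicit constants may now depend on $C_1$, and $\epsilon$ is small depending on $C_1$. The symbol $C_0$ denotes constants independent of $C_1$.

\begin{lemma}\label{table}
For $\nu<N'\le N$,
\begin{equation}\label{pairs}
\sum_\lambda\min(1,\lambda/N)^{1/2}\cL_\lambda(\phi_N,\phi_{N'})+\frac{Y(\phi_N,\phi_{N'})^2}{N'}\ls\alpha_N^2\alpha_{N'}^2 .
\end{equation}
For $N\gg\nu$ the same holds with $\phi_{N'},N',\alpha_{N'}$ replaced by $\phi_{\le\nu},\nu,1$.
\end{lemma}

\emph{Proof:} Only $\lambda\ls N$ occurs, and only $\lambda\sim N$ if $N'<N/8$. So the bound for $\cL_\lambda$ follows from theorem \ref{virial}, \eqref{Ssum} and \eqref{mass}. For $\phi_{\le\nu}$ use the last assertion of theorem \ref{virial} and $S_0\le1$.

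For separated frequencies, the bound for $Y$ follows from lemma \ref{basic}(a). For comparable frequencies, apply lemma \ref{basic}(b) to $\phi_N/\alpha_N+c\,\phi_{N'}/\alpha_{N'}$, $c^4=1$, and polarize. $\Box$

Let $\gamma_Q=(\nu/Q)^{1/2}+\sum_{\nu<N\le Q}(N/Q)^{1/2}\alpha_N$. By Young's inequality, $\sum_{Q\ge N}\gamma_Q^2\ls\nu/N+T_\nu$. Sum \eqref{pairs} over the lower frequency by the triangle inequality, and over the higher frequency by orthogonality. For $N,q\gg\nu$ and $\nu\le Q\ls N$ this gives
\begin{equation}\label{conseq}
\begin{gathered}
Y(\phi_{\le Q},\phi_{\ge N})^2\ls Q\gamma_{2Q}^2T_N,\qquad H_q^2\ls\gamma_{Cq}^2T_{q/8},\\
Y(\phi_N)^2\ls N\alpha_N^2(\nu/N+T_\nu).
\end{gathered}
\end{equation}
In particular $Y(u)^2\ls\epsilon$, by \eqref{H2} and \eqref{H3}.

\begin{proposition}\label{middle}
$T_\nu+S_0\ls\epsilon^{1/2}$.
\end{proposition}

\emph{Proof:} For fixed $C$ and all $q$,
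\begin{equation}\label{crude}
\sum_{\lambda\ge q}\cL_\lambda(\phi_{\le C\max(q,1)})\ls\frac\epsilon{\min(q,1)} .
\end{equation}
To see this, decompose both arguments by lemma \ref{basic}(c). The pair $(u,u)$ contributes $O(\epsilon/q)$ by \eqref{H2}. By lemma \ref{table}, the other pairs contribute $O(\min(q,1)^{-1/2}T_1(1+T_\nu))$. It follows from \eqref{crude} and lemma \ref{basic}(a) that $H_q(\xi)^2\ls\epsilon/\min(q,1)$ for $|\xi|\ls\max(q,1)$.

The bound $\cL_\lambda\ls\epsilon/\lambda$ is too weak to sum in \eqref{source}, so we improve it away from the origin. Let
\[
n(\xi,r)=\sum_\lambda\min(1,\lambda/r)^{1/2}\cL_\lambda(\phi_{\xi,r}).
\]
Call $(\xi,r)$ admissible if $\epsilon^{3/4}+2^{20}r\le|\xi|\le2^{10}-2^{20}r$. Let $\Phi$ be the supremum of $r\,n(\xi,r)$ over admissible pairs. It is finite by \eqref{finite}.

For an admissible pair, $m(\phi_{\xi,4r})\ls\epsilon^{1/2}$ by \eqref{H1}. Use \eqref{crude} for $\lambda>r$. For $\lambda\le r$, apply \eqref{bil} and \eqref{Ssum} with $v=w=\phi_{\xi,4r}$. Then \eqref{source} and \eqref{Z} give
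\[
n(\xi,r)\ls\frac\epsilon r+\epsilon^{1/2}\sigma(\xi,4r)\ls\frac\epsilon r+\epsilon^{1/2}n(\xi,2^{14}r).
\]
The ball $B(\xi,2^{15}r)$ is covered by $O(1)$ balls $B(\xi',r/2)$ centered in it, and each $(\xi',r/2)$ is admissible. Hence $\Phi\ls\epsilon+\epsilon^{1/2}\Phi$, and so $\Phi\ls\epsilon$.

By \eqref{Z}, $\beta_N^2\ls\epsilon/N$ for $\nu/8\le N\le8$. Therefore $R_N\ls\epsilon/N$ for $\nu\le N\le1$. Now \eqref{RN} gives $T_\nu\ls\epsilon/\nu$ and $S_0\ls\epsilon^{1/2}\nu^{-1}Y(u)\ls\epsilon/\nu$. $\Box$

\begin{theorem}\label{recursion}
For $N\ge\epsilon^{2/5}$ we have $\sum_{N'\ge N}R_{N'}\ls\epsilon^{1/20}T_{2^{-40}N}$. Consequently
\begin{equation}\label{rec}
T_N\le C_0\|1_{|\nabla|\ge N/4}\phi(0)\|_2^2+C\epsilon^{1/20}T_{2^{-40}N}.
\end{equation}
\end{theorem}

\emph{Proof:} For $N\gtrsim\epsilon^{2/5}$ we have $\nu/N+T_\nu\ls\epsilon^{1/10}$. So \eqref{conseq} handles the terms with $H_q$.

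Split the sum in $\beta_N^2$ at $q=\epsilon^{1/10}N$. By \eqref{Z}, lemma \ref{basic}(c) and lemma \ref{table}, the lower part is at most a constant times
\[
\sum_{N/8\le N'\le8N}\sum_\lambda\min(\epsilon^{1/10},\lambda/N)^{1/2}\cL_\lambda(\phi_{N'})\ls(\epsilon^{1/20}+T_\nu)\sum_{N/8\le N'\le8N}\alpha_{N'}^2 .
\]
The rest of $\beta_N^2$ is at most $C\epsilon^{-1/20}N^{-1}Y(\phi_N)^2\ls\epsilon^{1/20}\alpha_N^2$, by \eqref{conseq}. Summing in $N$ and using \eqref{RN} finishes the proof. $\Box$

Iterating \eqref{rec} sixty times and using $T_\nu\le1$ gives
\begin{equation}\label{tails}
T_N\le C_0\epsilon^2N^{-2}\qquad\text{for }\epsilon^{1/3}\le N\le1 .
\end{equation}
Thus $R_1\ls\epsilon^{2+1/20}$. By \eqref{RN} and \eqref{conseq},
\begin{equation}\label{f1}
\sup_z\|\overline{w^z}f_1\|_*\ls\epsilon^{1+1/40}Y(w),\qquad H_q\ls\epsilon^{5/4}\quad\text{for }q\gtrsim1 .
\end{equation}
Splitting $u$ at frequency $\epsilon^{1/3}$, and using $Y(\phi_N)\ls\epsilon N^{-1/2}$ above that frequency,
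\begin{equation}\label{Yder}
Y(u)\ls\epsilon^{1/2},\qquad Y(\nabla u)\ls\epsilon^{5/6},\qquad Y(\Delta u)\ls\epsilon .
\end{equation}
Finally, let $v,w$ be smooth projections of $\phi$ at unit scale, with $v$ of frequency $\ls1$. Then
\begin{equation}\label{count}
Y(v,w)\ls\epsilon^{1/2},\quad\epsilon^{5/4},\quad\epsilon^2,
\end{equation}
according as none, one or both of them have frequency $\gtrsim1$.

\section{Energy estimates}

We keep the assumptions of section 4. Let $\Pi=P_{\le1/16}$ and $\cA=\Pi A$. Here $D,\rho,j,J$ refer to $u$ and $\cA$, and the densities of $\phi$ carry a subscript. Put
\begin{gather*}
\varsigma=\Pi\rho_\phi-\rho,\qquad\mathcal R=\Pi(A\otimes A)-\cA\otimes\cA,\qquad b=\operatorname{tr}\mathcal R-g\varsigma,\\
\mathbf k=\rho\,\Pi j_\phi-j\,\Pi\rho_\phi,\qquad\mathbf r=\Pi(A\rho_\phi)-\cA\,\Pi\rho_\phi .
\end{gather*}
Then $\cA^e=A[\varsigma]$, and
\[
(i\partial_t-\Pi A_0-b)u+D_kD_ku+g\rho u=f_1 .
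\]
This equation has electric field $\Pi J_\phi^\perp-\nabla b$ and magnetic field $-\frac12\Pi\rho_\phi$. Hence the errors in \eqref{laws} are
\begin{equation}\label{errors}
\begin{aligned}
e_0&=2\im(\bar uf_1),\\
(e_1,e_2)&=(\mathbf k+\rho\mathbf r)^\perp-\rho\nabla b+\re(\bar f_1Du-\bar uDf_1).
\end{aligned}
\end{equation}
The energy $\tilde E=\int|Du|^2-\frac g2\rho^2$ satisfies
\begin{equation}\label{dE}
\begin{aligned}
\frac12\frac{d\tilde E}{dt}={}&\int\big(\Pi j_\phi\wedge j+\mathbf k\wedge\cA+\mathbf r\wedge J-\nabla b\cdot J\big)\\
&+\re\la if_1,D_kD_ku+g\rho u\ra .
\end{aligned}
\end{equation}

\begin{proposition}\label{increments}
$\int_Ie\,dt\ls\epsilon^{3/2}$ and $\int_I|d\tilde E/dt|\,dt\ls\epsilon^{2+1/40}$.
\end{proposition}

\emph{Proof:} By \eqref{H1} and the Gagliardo--Nirenberg and Bernstein inequalities, $\|\Pi\rho_\phi\|_2\ls\epsilon$, $\|\Pi\rho_\phi\|_4\ls\epsilon^{3/2}$ and $\|u\|_\infty\ls\epsilon^{3/4}$. Since $\|A[F]\|_\infty\ls\|F\|_1^{1/3}\|F\|_4^{2/3}$,
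\begin{equation}\label{AT}
\|\cA\|_\cT+\|\rho\|_\cT\ls\epsilon .
\end{equation}
The function $f_1$ has frequency $O(1)$. So the terms containing it are acceptable by \eqref{f1}, \eqref{Yder} and \eqref{AT}. For the others let $l=\phi_{\le1/64}$. Observe that $\Pi$ acts as the identity on expressions quadratic in $l$.

\emph{The term $\mathbf k$.} Let $k$ be the kernel of $\Pi$ and $U_z=u\overline{\phi^z}$. Then
\[
\mathbf k=-\int k(z)\im(\bar U_z\nabla U_z)\,dz .
\]
Write each of the four factors as $l$ plus a function of frequency at least $1/64$. The term with four factors $l$ is $\rho_lj_l-j_l\rho_l=0$. By \eqref{dual} and \eqref{count}, $\|\mathbf k\|_*\ls\epsilon^{7/4}$. By \eqref{AT} its contribution to \eqref{dE} is $O(\epsilon^{11/4})$.

\emph{The term $\Pi j_\phi\wedge j$.} Since $\int\nabla\rho_\phi^z\wedge\nabla\rho\,dx=0$,
\[
\int\Pi j_\phi\wedge j\,dx=-\re\iint k(z)\,\nabla(u\overline{\phi^z})\wedge\overline{(\nabla u\,\overline{\phi^z})}\,dx\,dz .
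\]
Again the term with four factors $l$ vanishes. In every other term one factor has frequency at least $1/64$. The frequencies sum to zero, so a second factor has frequency $\gtrsim1$. By \eqref{count}, the total is $O(\epsilon^{5/4}\epsilon^{5/4}+\epsilon^{1/2}\epsilon^2)$ in $L^1_t$.

\emph{The terms with $\mathbf r$ and $b$.} By \eqref{euler} and its analogue for $\cA$, the vector $\mathbf r$ is a combination of first derivatives of $\mathcal R$. In the notation \eqref{Xi},
\[
\mathcal R=\sum_{q>1/64}\Pi\,\Xi_q-\sum_{1/64<q\le1/16}\Xi_q .
\]
So \eqref{cubic} with $\xi=0$ and $r=0$, together with \eqref{f1}, gives
\[
\|\nabla\mathcal R\,u\bar w\|_*\ls\sum_{q>1/64}q^{-1/2}H_qY(w)\ls\epsilon^{5/4}Y(w).
\]
Write $\varsigma=\varsigma'+\varsigma''$, where $\varsigma'=\Pi|\phi_{\le16}|^2-\rho$. The terms quadratic in $l$ cancel in $\varsigma'$, so $\|\varsigma'\|_{L^2_t\dot H^{1/2}}\ls\epsilon^{5/4}$. The remainder $\varsigma''$ is a sum of terms $\Pi(\phi'\overline{\phi''})$, where $\phi',\phi''$ are averages of translates of $\phi_{>4}$. In $\nabla\varsigma''u\bar w$ we pair $\overline{\phi''}$ with $u$, which gives a product of frequency at least $2$, and we pair $\phi'$ with $\bar w$. By \eqref{dual} and \eqref{count}, $\|\nabla\varsigma\,u\bar w\|_*\ls\epsilon^{5/4}Y(w)$.

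Taking $w=u$ and $w=\nabla u$, these terms contribute $O(\epsilon^{7/4})$ to \eqref{errors} and $O(\epsilon^{25/12})$ to \eqref{dE}.

\emph{The term with $\cA^e$.} By \eqref{AF}, $A[\varsigma']$ contributes $O(\epsilon^{7/4})$ to $\int e$. Since $\|P_{\le q}A[\varsigma'']\|_\infty\ls q$,
\[
|A[\varsigma'']|^2\ls\sum_{q\le1}q|P_qA[\varsigma'']|\ls\sum_{\phi'}\sum_{q\le1}\omega_q*|\phi'|^2,
\]
where $\phi'$ runs over the factors of $\varsigma''$. We have $\||x|^{-1}*\rho\|_\infty\ls1$. By \eqref{avg} and lemma \ref{table}, this part therefore contributes at most $C\sum_{q\le1}q\sum_{\lambda\ge1}\cL_\lambda(u,\phi_{>4})\ls T_1\ls\epsilon^2$. $\Box$

\emph{Proof of theorem \ref{uniform}:} The solution is global by theorem \ref{lwp} and lemma \ref{coercive}. We first close the bootstrap.

With $h=\phi-l$ we have $\|\varsigma\|_{4/3}\ls\|l\|_4\|h\|_2+\|h\|_2^2\ls\epsilon^{3/2}$. Hence $\|\cA^eu\|_2\ls\epsilon^2$ and $\tilde E=E(u)+O(\epsilon^3)$. Proposition \ref{increments} and lemma \ref{coercive} give
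\[
\|\nabla u(t)\|_2+\|Du(t)\|_2\le C_0\epsilon .
\]
Together with \eqref{tails}, this proves \eqref{H1} with $C_0$ in place of $C_1$. Proposition \ref{morawetz} with $\delta=C_0\epsilon$ does the same for \eqref{H2}. Proposition \ref{middle} and \eqref{tails} improve \eqref{H3}. So all the assumptions are improved if $C_1$ is large and $\epsilon$ is small.

The space-time quantities in \eqref{H2} and \eqref{H3} are monotone and subadditive in $I$. By \eqref{finite}, lemma \ref{basic}, \eqref{Z} and \eqref{RN}, they are $O(|I|)$, with a constant depending on $\epsilon$ and $\|\phi\|_{L^\infty_tH^1}$. Thus they are continuous in $t_1$, and the assumptions hold for small $t_1$. Hence they hold for all $t_1$. Negative times follow by time reversal, combined with a spatial reflection.

By scaling it suffices to prove \eqref{nocascade} for $N=1$. If its right side is small, this is \eqref{H1}. Otherwise it follows from conservation of charge. For large $N$, rescaling \eqref{H2} with $\epsilon=\|\nabla\phi_0\|_2/N$ gives $\||\phi_{\le N}|^2\|^2_{L^2_t\dot H^{1/2}}\ls\|\nabla\phi_0\|_2$. Letting $N\to\infty$ proves \eqref{globalmor}. $\Box$

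\section{Scattering}

Let $\phi$ be as in theorem \ref{main}. As in \cite{TY}, we use the pseudoconformal transformation
\begin{equation}
\tilde\phi(t,y)=s\,e^{-is|y|^2/4}\phi(s,sy),\qquad s=-1/t,\quad-1\le t<0 .
\end{equation}
The nonlinearity commutes with multiplication by $e^{ic|x|^2}$, because $\kappa(z)\wedge z=0$ in \eqref{null}. So the transformation preserves the equation.

\begin{proposition}\label{weak}
$\sup_t\|P_{>N}\tilde\phi(t)\|_2\to0$ as $N\to\infty$, and $\tilde\phi(t)$ has a weak limit in $L^2$ as $t\to0$.
\end{proposition}

\emph{Proof:} Approximate $\phi(1)$ in $H^1$ by Schwartz functions of the same charge. The corresponding solutions $\phi^n$ are smooth, and $x\phi^n\in C_tL^2$ by the continuity equation. Hence $\tilde\phi^n\in C([-1,0);H^1)$. By theorem \ref{lwp}, $\tilde\phi^n(t)\to\tilde\phi(t)$ in $L^2$ for each $t$. Applying \eqref{nocascade} to $\tilde\phi^n$ proves the first claim.

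For the second, fix $\psi$ with $\hat\psi\in C_0^\infty$. It suffices to bound the total variation of $\la\tilde\phi^n(t),\psi\ra$ uniformly in $n$. After one fixed rescaling, $\hat\psi$ is supported in the unit ball, and sections 4 and 5 apply to every $\tilde\phi^n$ on every interval $I=[-t_0,-t']$. Here $t_0$ is fixed and $t'>0$ is arbitrary. We now write $\phi$ for $\tilde\phi^n$, and $\rho,j,J,D$ refer to $\phi$. Constants may depend on anything except $n$ and $t'$.

Conservation of energy, \eqref{globalmor} and the inequality $\|\rho\|_2^3\ls\|\rho\|^2_{\dot H^{1/2}}$, all used in the original variables, give
\begin{equation}\label{inherit}
\|(y+2it\nabla)\phi\|_2+|t|\|\rho\|_2\ls1,\qquad\int_I|t|\|\rho\|_2^2\,dt\ls1 .
\end{equation}

\emph{Local smoothing.} Let $w$ be independent of time, with $\hat w\in C_0^\infty(B(0,1))$. Apply the last assertion of theorem \ref{virial} to the pieces of $\phi_N$ and to $w$, with $\mu'=0$ and $f'=\Delta w$. For $N$ larger than a constant $N_1$, this gives $\sum_\lambda\cL_\lambda(\phi_N,w)\ls\alpha_N^2$. In particular $Y(\psi)\ls1$.

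We also use \eqref{identity} with the time dependent weight
\[
\Theta=\min\big(1,\,100N|t|/\la z-z_0\ra\big),
\]
which adds the term $\iint\partial_t\Theta|U|^2$. Where $\Theta<1$ we have $-\partial_t\Theta=100N/\la z-z_0\ra\ge100N|\nabla\Theta|$, so this term dominates the terms with $\nabla\Theta$. Choose $w$ with $|w|\ge1$ on the unit ball. For $v=\phi_N$ and $v=N^{-1}\nabla\phi_N$, the two estimates give
\begin{equation}\label{smoothing}
\int_I\int\frac{N|v|^2}{\la y\ra^2}\,dy\,dt+\int_I\int_{\la y\ra\ge200N|t|}\frac{N|v|^2}{\la y\ra}\,dy\,dt\ls\alpha_N^2 .
\end{equation}

\emph{Angular derivatives.} The following is a form of the Morawetz estimate of \cite{Na}. By \eqref{inherit},
\[
\mathcal N(t)=t\int\nabla\la y\ra\cdot J-\frac12\int\la y\ra\rho=\int\frac y{\la y\ra}\cdot\Big(tJ-\frac y2\rho\Big)-\frac12\int\frac\rho{\la y\ra}
\]
is bounded. By \eqref{laws} with zero errors,
\[
\dot{\mathcal N}=t\int\Big(2\frac{|D\phi|^2+|y\wedge D\phi|^2}{\la y\ra^3}-\frac12\rho\,\Delta^2\la y\ra-\frac g2\rho^2\Delta\la y\ra\Big)dy .
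\]
Let $\Omega=y\wedge\nabla$, which commutes with $P_N$. Since $\|A\phi\|_2\ls\|\rho\|_2$, almost orthogonality and \eqref{inherit} give
\begin{equation}\label{angular}
\sum_{N\ge1}\int_I|t|\,\|\la y\ra^{-3/2}\Omega\phi_N\|_2^2\,dt\ls\int_I|t|\,\|\la y\ra^{-3/2}\Omega\phi\|_2^2\,dt\ls1 .
\end{equation}

\emph{The variation.} We have $i\partial_t\la\phi,\psi\ra=\la-\Delta u+\cV_{\le1/16}u+f_1,\psi\ra$. The term with $f_1$ is integrable by \eqref{f1}. The functions $u$, $\Pi A$ and $\Pi\rho$ are bounded, and
\[
\|\Pi\Delta^{-1}\partial_k\partial_l(A_kA_l)\|_\infty\ls\|A\|_3^2\ls\|\rho\|_2^{2/3}\ls|t|^{-2/3}.
\]
It remains to show that $W=\Pi\Delta^{-1}\curl j$ satisfies $\int_I|W(t,x)|\,dt\ls\la x\ra^3$.

The kernel $\Pi\kappa(y)$ is $y$ times a function of size $O(\la y\ra^{-2})$. Also
\[
|\Pi\kappa(x-y)-\Pi\kappa(-y)|\ls\la x\ra^3\la y\ra^{-2}.
\]
Up to a bounded contribution to $W$, we may replace $j$ by the sum of $\im(\bar\phi_N\nabla\phi_{N'})$ over $N\ge4N_1$ and $N/4\le N'\le4N$. Hence
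\[
|W(t,x)|\ls\la x\ra^3\Big(1+\sum_{N\sim N'}\int\frac{|\phi_N|\,(|\nabla\phi_{N'}|+|\Omega\phi_{N'}|)}{\la y\ra^2}\,dy\Big).
\]
Since $\sum_{N\ge1}\alpha_N^2\ls1$, \eqref{smoothing} bounds the time integral of the terms with $\nabla$. It also bounds the terms with $\Omega$ on the set $\la y\ra\ge800N|t|$. On the complement,
\[
\frac{|\phi_N||\Omega\phi_{N'}|}{\la y\ra^2}\le\frac{N|\phi_N|^2}{\la y\ra^2}+\frac{800|t|\,|\Omega\phi_{N'}|^2}{\la y\ra^3},
\]
and \eqref{smoothing} and \eqref{angular} apply. $\Box$

\emph{Proof of theorem \ref{main}:} The pseudoconformal transformation maps free solutions to free solutions. More precisely,
\[
e^{-it\Delta}\tilde\phi(t)=\mathcal Ue^{-is\Delta}\phi(s),
\]
where $\mathcal UF(y)=c\hat F(y/2)$ is a fixed unitary map. By proposition \ref{weak}, $e^{-is\Delta}\phi(s)$ therefore has a weak limit $\phi_+$ as $s\to\infty$, and it is tight in space. It is also bounded in $H^1$. By Rellich's theorem it converges strongly in $L^2$, and $\phi_+\in H^1$.

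Finally, rescale so that $\|\nabla\phi_0\|_2\le\epsilon$, with $\epsilon$ so small that the factor $C\epsilon^{1/20}$ in \eqref{rec} is less than $2^{-81}$. Multiply \eqref{rec} by $N^2$, sum over $1\le N\le N^*$, and absorb the last term. The resulting bound is independent of $N^*$ and $I$, so
\[
\sum_{N\ge1}N^2\sup_{s\ge0}\|\phi_N(s)\|_2^2<\infty .
\]
Thus the high frequencies are uniformly small in $H^1$, and the convergence holds in $H^1$. The limit as $s\to-\infty$ follows by time reversal. $\Box$

\end{document}
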